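# Spin(7) Instantons on a Compact Calabi-Yau 4-Fold: Failure of the Hermitian Yang-Mills Condition and of Deformation Invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Spin(7) instantons with structure group SO(3) on complete intersections of a quadric and a quintic in $\mathbb P^6$. These are compact Calabi-Yau 4-folds with holonomy SU(4). For an open set of them we determine the whole compactified moduli space on a certain bundle. It is a single smooth, regular instanton, and this instanton is not Hermitian Yang-Mills (HYM). We then deform the 4-fold to one where the compactified moduli space is empty. The count of instantons is therefore not a deformation invariant, and no correction by Cayley cycles or singular connections can repair it. A quotient gives the same conclusion for an index zero problem on a Spin(7) orbifold.

**Contents.** 1. Introduction. 2. Ideal Instantons: Energy and Regularity. 3. HYM Connections on the Hodge Locus. 4. The Period. 5. Spin(7) Instantons off the Hodge Locus.

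## 1 Introduction

### 1.1 Summary

On a Calabi-Yau 4-fold, HYM connections are Spin(7) instantons. The converse holds on a compact 4-fold if the bundle carries an HYM connection (Lewis [11]). Papoulias [17] showed that it fails for SO(3) connections over the noncompact Stenzel manifold. His non-HYM instantons degenerate along a Cayley sphere to an HYM connection on another bundle, and he suggested that this may be a general feature of the compactification. On tori, one can obtain non-HYM instantons by rotating the complex structure (compare Muñoz [13]). To our knowledge, no compact example with holonomy SU(4) has been published.

Compactifications matter because of the proposal to define invariants by counting instantons (Donaldson, Thomas [6]; Tian [21]). Examples on compact Spin(7) manifolds have been built by gluing (Lewis [11], Tanaka [19], Walpuski [24], Galdeano, Platt, Tanaka, Wang [7]), which describes only part of a moduli space. Bubbling is expected to change the naive count, and the proposed remedy is to add contributions from calibrated submanifolds (Donaldson, Segal [5], in dimension seven). Joyce [10] argues conjecturally that this remedy has limits in the $G_2$ setting. On a Calabi-Yau 4-fold there are algebraic invariants as long as the Chern classes stay of Hodge type (Borisov, Joyce [3]; Oh, Thomas [15]; Bae, Kool, Park [1]). We compute what happens when they do not.

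In section 2, we extend Lewis's energy argument to the compactified moduli space. In section 3, we classify the HYM connections of least energy on 4-folds that cover a quadric. In section 4, we compute the period that controls the energy and find a simple zero of it. In section 5, we deform the HYM connection and assemble the moduli space.

### 1.2 The Quadric-Quintic 4-Folds

#### 1.2.1 The Underlying Manifold and the Bundle

Let $[x_0:\dots:x_5:y]$ be coordinates on $\mathbb P^6$ and put $q=x_0^2+\dots+x_5^2$. For $t\in\mathbb C$ and a quintic $f$, write $z=(t,f)$ and
$$X_z=\{q=ty^2,\ f=0\}.$$
Let $B$ be the set of $z$ for which $X_z$ is a smooth complete intersection. Every smooth quintic section of a smooth quadric occurs. By the Lefschetz theorem, $X_z$ is simply connected and $H^2(X_z,\mathbb Z)=\operatorname{Pic}X_z=\mathbb ZH$, where $H$ is the hyperplane class and $H^4=10$.

Let $B_0\subset B$ be the connected hypersurface $t=0$. For $z\in B_0$ the vertex $[0:\dots:0:1]$ is not on $X_z$. Forgetting $y$ then gives a flat cover of degree five,
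$$\pi:X_z\to Q=\{q=0\}\subset\mathbb P^5,\qquad \pi_*\mathcal O=\textstyle\bigoplus_{j=0}^4\mathcal O(-j).$$
The quadric $Q=\mathrm{Gr}(2,4)$ has two stable spinor bundles $S_\pm$ of rank two (Ottaviani [16]). They have $c_1=-H$, and $c_2(S_\pm)=\Pi_\pm$ are the two classes of planes. Let $P$ be the SO(3)-bundle associated to $\pi^*S_+$. Then
$$w_2(P)=H \bmod 2,\qquad \kappa(P):=-\tfrac14p_1(P)=\tfrac14H^2+\alpha,\qquad \alpha=\tfrac12\pi^*(\Pi_+-\Pi_-).$$
The class $\alpha$ is nonzero and primitive. Over a ball or a path in $B$ we identify all the $X_z$ with one smooth manifold $X$, and so transport $P$ and $\alpha$.

#### 1.2.2 The Spin(7) Structures

Let $\omega_z$ be the Ricci-flat Kähler form in the class $H$. Its holonomy is SU(4) (Joyce [9]). Let $\Omega_z$ be the residue holomorphic volume form, rescaled so that $\omega^4/24=\Omega\wedge\bar\Omega/16$. We fix its phase by a constant in section 4. The metric carries a circle of torsion-free Spin(7) structures
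$$\Phi_{z,\theta}=\tfrac12\omega_z^2+\operatorname{Re}(e^{i\theta}\Omega_z).$$
A connection is an instanton of phase $\theta$ if $*F_A=-\Phi_{z,\theta}\wedge F_A$, that is, if $\pi_7F_A=0$. The *period* of $P$ is
$$W(z)=\int_X\alpha\wedge\Omega_z .$$
We shall see that instantons can only have phase $-\arg W$ when $W\neq0$. It is therefore natural to treat $\theta$ as an unknown, as for special Lagrangians.

### 1.3 The Compactified Moduli Space and the Results

Use the norm $|\xi|^2=-\operatorname{tr}\xi^2$ on $\mathfrak{so}(3)=\mathfrak{su}(2)$, and write $\kappa(A)=\frac1{8\pi^2}\operatorname{tr}(F_A\wedge F_A)$. Following Tian [21], an *ideal instanton* of phase $\theta$ is a pair $(A,C)$ with the following properties.

1. $A$ is a smooth instanton of finite energy on $P'|_{X\setminus\Sigma}$. Here $\Sigma$ is closed, $\mathcal H^4(\Sigma)<\infty$, and $P'$ is an SO(3)-bundle on $X$ with $w_2(P')=w_2(P)$.
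2. $C$ is an integer rectifiable 4-current of finite mass calibrated by $\Phi_{z,\theta}$.
3. The current $T=\kappa(A)+C$ is closed and represents $\kappa(P)$.

This covers limits of smooth instantons on $P$. It also covers every pair of a lower energy instanton and a Cayley cycle that could enter a correction term.

Let $\overline{\mathcal M}(z)$ be the set of triples $(\theta,A,C)$, up to isomorphism away from the singular sets. A point is *smooth* if $C=0$ and $A$ extends smoothly to $X$. A smooth point is *regular* if the linearisation of
$$(a,\theta)\mapsto\big(d_A^*a,\ \pi_7^\theta F_{A+a}\big)\tag{1.1}$$
is invertible.

**Theorem 1.1.** *Each point of $B_0$ has a neighbourhood $U\subset B$ such that, for all $z\in U\setminus B_0$, the space $\overline{\mathcal M}(z)$ is a single point. This point is a smooth, regular instanton on $P$ with holonomy* SO(3). *It is not HYM, and $P$ has no holomorphic structure on $X_z$.*

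**Theorem 1.2.** *There is a path $z(s)$, $0\le s\le1$, in $B$ such that $z(0)$ is as in Theorem 1.1, while $\overline{\mathcal M}(z)$ is empty for all $z$ near $z(1)$. No smooth reducible instanton occurs along the path.*

**Theorem 1.3.** *The path can be chosen so that each $X_{z(s)}$ has an antiholomorphic involution $\sigma$ preserving $\Phi_{z(s),0}$, with fixed set $S^4$. The compact Spin(7) orbifold $X/\sigma$ has $b_1=b_2=0$, and $P$ descends to a bundle on which the instanton equation has index zero. At $s=0$ there is exactly one $\sigma$-invariant ideal instanton, and it is smooth, irreducible, infinitesimally rigid and unobstructed on $X/\sigma$. At $s=1$ there is none.*

Consider any count that equals the number of points mod 2 whenever the compactified moduli space consists of finitely many regular points. By Theorems 1.2 and 1.3, such a count is not deformation invariant, whatever weights it gives to Cayley cycles and singular connections. We do not obtain an example on a smooth manifold with holonomy exactly Spin(7).

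## 2 Ideal Instantons: Energy and Regularity

### 2.1 The Energy Identities

Fix $(z,\theta)$, and write $\Phi=\Phi_{z,\theta}$ and $\Omega_\theta=e^{i\theta}\Omega_z$. The form $(u,v)\mapsto *(u\wedge v\wedge\Omega_\theta)$ is real and positive definite on a real form $\Lambda^{0,2}_+$ of $\Lambda^{0,2}$ (Donaldson, Thomas [6]). Replacing $\theta$ by $\theta+\delta$ multiplies $\Lambda_+^{0,2}$ by $e^{-i\delta/2}$.

For a real 2-form $F$, put $\varphi=F^{2,0}+F^{0,2}$. Split it as $\varphi_++\varphi_-$ using $\Lambda^{0,2}=\Lambda^{0,2}_+\oplus i\Lambda^{0,2}_+$. Then $\pi_7F$ is the sum of $\varphi_+$ and the $\omega$-component of $F$, and
$$-F\wedge F\wedge\Phi=(|F|^2-4|\pi_7F|^2)\,\mathrm{vol},\tag{2.1}$$
$$-F\wedge F\wedge\operatorname{Re}\Omega_\theta=2(|\varphi_-|^2-|\varphi_+|^2)\,\mathrm{vol},\tag{2.2}$$
$$F\wedge F\wedge\operatorname{Im}\Omega_\theta\ \text{ is bilinear in }(\varphi_+,\varphi_-).\tag{2.3}$$

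The 4-form dual to a Cayley plane is $-F\wedge F$, where $F$ is a unit anti-self-dual form on the normal plane. This $F$ also satisfies $\pi_7F=0$. For an ideal instanton, put
$$m=T\wedge\Phi=\tfrac1{8\pi^2}|F_A|^2\,\mathrm{vol}+\|C\|.$$
At $m$-almost every point, the density of $T$ with respect to $m$ is then $-\sum_aF^a\wedge F^a$, with $\pi_7F^a=0$ and $\sum|F^a|^2=1$. Put $\rho=\sum|\varphi^a|^2$.

**Proposition 2.1.** *If an ideal instanton of phase $\theta$ exists on $X_z$, then*
$$e^{i\theta}W=|W|=2\int\rho\,dm,\qquad m(X)=\tfrac54+|W|,\tag{2.4}$$
$$\|\alpha^{3,1}\|^2\le c\,|W|\big(\tfrac54+|W|\big),\tag{2.5}$$
*where $c$ is locally bounded in $z$.*

*Proof.* Pair the closed current $T$ with $\Omega_\theta$ and with $\Phi$. Identities (2.1)–(2.3) and $\frac12\kappa(P)\cdot H^2=\frac54$ give (2.4). The components of $T$ not of type $(2,2)$ have mass at most a constant times $\int\sqrt\rho\,dm$. Pairing with harmonic $(1,3)$-forms and applying Cauchy-Schwarz gives (2.5). ∎

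**Proposition 2.2.** *A smooth instanton on a bundle with $w_2=H$ has holonomy* SO(3).

*Proof.* The holonomy is connected, so otherwise the adjoint bundle splits as $\mathbb R\oplus L$. The curvature of $L$ is orthogonal to $\omega$, so $c_1(L)\cdot H^3=0$. Hence $c_1(L)=0$ and $w_2=0$. ∎

### 2.2 Monotonicity and Regularity

We use the following theorem (Tao, Tian [20], Theorem 1.1). Let $A$ be a stationary Yang-Mills connection on a ball, smooth off a closed set of finite codimension four measure. If its scale-invariant energy is small, then on a smaller ball it is gauge equivalent to a smooth connection, with bounds on all derivatives.

**Proposition 2.3.** *For $z$ in a compact set, there are $K,R_0,\varepsilon_0,c_0>0$ such that every ideal instanton satisfies the following for $r\le R\le R_0$.*

1. $r^{-4}m(B_r(x))\le KR^{-4}m(B_R(x))$.
2. *If $m(B_R(x))\le\varepsilon_0R^4$, then on $B_{c_0R}(x)$ we have $C=0$, and $A$ is smooth in a suitable gauge, with all derivatives bounded in terms of $R$.*

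*Proof.* For a vector field $v$ the form $\mathcal L_v\Phi$ is exact, so $\langle T,\mathcal L_v\Phi\rangle=0$. The term $|\pi_7F|^2$ in (2.1) vanishes to second order when $\Phi$ is moved by the flow of $v$. Hence $\langle T,\mathcal L_v\Phi\rangle$ is the first variation of $\frac1{8\pi^2}\|F_A\|^2+\operatorname{mass}(C)$ under the change of metric $\mathcal L_vg$. The pair $(A,C)$ is thus stationary. The usual radial choice of $v$ gives (1), as in Tian [21], sections 2.1 and 4.5.

The measure $\|C\|$ has 4-density at least one almost everywhere on itself. So (1) forces $C=0$ on $B_{R/2}(x)$ when $\varepsilon_0$ is small. There $A$ itself is stationary, and the theorem of Tao and Tian gives (2). ∎

## 3 HYM Connections on the Hodge Locus

Slopes $\mu$ are measured in units of $H$, and stability means slope stability. We use Bogomolov's inequality, and the fact that semistability is preserved by finite pullback (Huybrechts, Lehn [8]).

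### 3.1 Passage to Reflexive Sheaves

**Proposition 3.1.** *Let $z\in B$, and let $Z\subset X_z$ be closed with $\mathcal H^4(Z)<\infty$. Let $A$ be an HYM connection on an* SO(3)*-bundle over $X_z\setminus Z$ with $w_2=H$. Suppose $\int_{B_r}|F_A|^2\le cr^4$ for all balls. Then $A$ comes from a stable reflexive sheaf $E$ of rank two with $\det E=\mathcal O(-1)$. It is smooth wherever $E$ is locally free, and*
$$c_2(E)\cdot H^2=\tfrac52+\int\kappa(A)\wedge\omega^2 .\tag{3.1}$$

*Proof.* Lift $A$ to a Hermitian-Einstein U(2)-connection with determinant $\mathcal O(-1)$. By Bando and Siu [2], Theorems 2 and 3, a Hermitian-Einstein bundle with $L^2$ curvature off such a set extends to a polystable reflexive sheaf $E$, and the metric is smooth where $E$ is locally free. Since $c_1(E)$ is odd and $\operatorname{Pic}X=\mathbb ZH$, the sheaf is stable.

The singular set of $E$ has complex dimension at most one, so it is covered by $O(r^{-2})$ balls of radius $r$. A cutoff function $\chi$ at this scale has $\int|d\chi||F_A|^2=O(r)$. We may therefore replace $\omega$ in (3.1) by the Fubini-Study form. The integral is then an average of integrals of $\kappa(A)$ over linear surface sections. Almost all of these miss the singular set, and each gives $(c_2(E)-\frac14H^2)\cdot H^2$. ∎

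### 3.2 Classification of the Sheaves of Least Energy

Let $z\in B_0$. We push sheaves forward to $Q$, where multiplication by $y$ acts as a Higgs field. Bounding the gaps between Harder-Narasimhan slopes by a Higgs field is a familiar device (Nitsure [14]). The number five below also appears in the sharpened Bogomolov inequality for quadric-quintic surfaces (Li [12]). We need the case of equality on the 4-fold.

**Theorem 3.2.** *Let $E$ be a stable reflexive sheaf of rank two on $X_z$, with $\det E=\mathcal O(-1)$ and $c_2(E)\cdot H^2\le5$. Then $E\cong\pi^*S_+$ or $E\cong\pi^*S_-$. In particular, $c_2(E)\cdot H^2=5$.*

*Proof.* **Step 1: a lower bound on the slopes.** The sheaf $V=\pi_*E$ is reflexive of rank ten. We have $E^*\cong E(1)$, and the relative dualising sheaf of $\pi$ is $\mathcal O(4)$. Hence $V^*\cong V(5)$. List the Harder-Narasimhan slopes of $V$, repeated according to rank, as
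$$a_1-\tfrac52\ge\dots\ge a_{10}-\tfrac52 .$$
Self-duality gives $a_{11-j}=-a_j$, so $a_5\ge0$.

For a sheaf $G$ on $Q$, put $\nu(G)=\frac12H^2\cdot[\operatorname{ch}(G)e^{5H/2}]_2$. If $G$ is semistable, Bogomolov's inequality reads $\nu(G)\le\frac12\operatorname{rk}(G)(\mu(G)+\frac52)^2$. Since $\operatorname{ch}_2(S_+)\cdot H^2=0$, we have $\nu(S_+(-j))=(2-j)^2-\frac14$. Compare $V$ with $\pi_*\pi^*S_+=\bigoplus_{j=0}^4S_+(-j)$ by Grothendieck-Riemann-Roch. This gives $\nu(V)=\frac{35}4+\frac12(5-c_2(E)\cdot H^2)$, and therefore
$$a_1^2+\dots+a_5^2\ge\tfrac{35}4.\tag{3.2}$$
Let $G$ be the first Harder-Narasimhan term of $V$. Adjunction gives a nonzero map $\pi^*G\to E$. So $\mu(G)\le-\frac12$, that is, $a_1\le2$.

**Step 2: the gaps.** Call $n$ a *break* if $a_n>a_{n+1}$, and let $V_n$ be the corresponding Harder-Narasimhan term, of rank $n$. Let $n'$ be the rank of $V_n+yV_n$ at the generic point, where $y$ now stands for $y/x_0$. Multiplication by $y$ is a map $V\to V(1)$. It sends $V_n$ into the term containing all the $a_j\ge a_n-1$. Thus
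$$a_{n'}\ge a_n-1.\tag{3.3}$$

The generic fibre of $V$ is a plane over the field $\mathbb C(X)=\mathbb C(Q)(y)$, which has degree five over $\mathbb C(Q)$. Suppose either that $n\le4$ and $n'\le n+1$, or that $n=n'=5$. We claim that $V_n$ lies in a $\mathbb C(X)$-line.

In the second case $V_n$ is itself such a line. In the first, the conditions $ye,\dots,y^{n-1}e\in V_n$ on $e\in V_n$ successively impose at most one linear equation each. They therefore have a solution $e\neq0$. The vectors $e,\dots,y^{n-1}e$ are independent, so they span $V_n$. This proves the claim.

In either case, $V_n\subset\pi_*\mathcal O(b)$ for a saturated subsheaf $\mathcal O(b)\subset E$, and $b\le-1$ by stability. Comparing degrees gives
$$a_1+\dots+a_n\le\textstyle\sum_{j=0}^{n-1}(\frac32-j).$$
This is impossible at a break $n=4$ or $5$, since then $a_1>0$. For $n=3$ it gives $a_3\le\frac12$. We deduce three bounds from (3.3).

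- $a_5\le\frac12$. If $5$ is not a break, then $a_5=0$. If it is, then $n'\ge6$ and $-a_5\ge a_5-1$.
- $a_4+a_5\le1$. If $4$ is not a break, then $a_4=a_5$. If it is, then $n'\ge6$ and $-a_5\ge a_4-1$.
- $a_3\le\frac32$. If $3$ is not a break, then $a_3=a_4\le1$. If it is, then either $a_3\le\frac12$, or $n'\ge5$ and $a_5\ge a_3-1$.

Hence $a_3^2+a_4^2+a_5^2\le\frac{13}4$. By (3.2), $2a_1^2\ge\frac{11}2$, so $a_1>\frac32\ge a_3$. Thus $G$ has rank at most two and $-1<\mu(G)\le-\frac12$. It follows that $G$ has rank two and slope $-\frac12$.

The map $\pi^*G\to E$ is now a nonzero map between stable reflexive sheaves of the same slope, so it is an isomorphism. In particular, $c_2(G)\cdot H^2\le1$.

**Step 3: identification of $G$.** Let $p:Q\to\mathbb P^4$ be the double cover that forgets $x_5$, and put $N=p_*G(1)$. This is a self-dual reflexive sheaf of rank four. We have $p_*S_\pm(1)\cong\mathcal O^4$, because $S_\pm$ have no intermediate cohomology, $h^0(S_\pm)=0$ and $h^0(S_\pm(1))=4$. Comparing as before gives
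$$\operatorname{ch}_2(N)\cdot H^2=1-c_2(G)\cdot H^2\ge0 .$$

Suppose $N$ is not semistable. Its first Harder-Narasimhan term $N_1$ has rank at most two by self-duality, and slope in $(0,\frac12]$ by adjunction. So it has rank two and slope $\frac12$, and $G(1)\cong p^*N_1$. Bogomolov's inequality gives $c_2(N_1)\cdot H^2\ge1$, whence $c_2(G)\cdot H^2\ge2$. This is a contradiction.

So $N$ is semistable with $c_1=0$ and $\operatorname{ch}_2\cdot H^2=0$. A reflexive sheaf with these properties is an extension of flat unitary bundles (Simpson [18], Theorem 2). Hence $N\cong\mathcal O^4$.

Multiplication by $x_5$ is now a $4\times4$ matrix of linear forms with square $-(x_0^2+\dots+x_4^2)$, and it determines $G$. Such a matrix is a four-dimensional module over the Clifford algebra $M_4(\mathbb C)\oplus M_4(\mathbb C)$. There are two such modules, and $S_+$ and $S_-$ account for both. ∎

### 3.3 The Deformation Complex

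The bundle $\pi^*S_+$ is stable. It therefore gives an HYM connection $A_0$ on $P$ (Uhlenbeck, Yau [22]), which is an instanton of every phase.

**Proposition 3.3.** *The operator $L_\theta=(d_{A_0}^*,\pi_7^\theta d_{A_0})$ is injective with one-dimensional cokernel. The cokernel has a smooth family of generators $(0,\psi_\theta)$ with $\psi_{\theta+2\pi}=-\psi_\theta$.*

*Proof.* We have $H^i(X,\operatorname{End}_0\pi^*S_+)=\bigoplus_{j=0}^4H^i(Q,\operatorname{End}_0S_+(-j))$. Apply Bott's theorem on $\mathrm{Gr}(2,4)$. The $j$-th summand has shifted weight $(4-j,1-j,1,0)$, which has a repeated entry unless $j=2$. For $j=2$ it contributes one dimension in degree two. So $H^2\cong\mathbb C$, and all other groups vanish.

On $(0,1)$-forms, $L_\theta$ is the operator $(\bar\partial^*,\pi_+\bar\partial)$. Its kernel is $H^1$. Its cokernel is the sum of $H^0$ and the real form of $H^2$ made of harmonic sections of $\Lambda_+^{0,2}\otimes\mathfrak{so}(3)_P$ (Donaldson, Thomas [6]). This real line rotates by $e^{-i\theta/2}$. ∎

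## 4 The Period

### 4.1 Derivation

Let $D\subset B$ be the open set where $f(\sqrt t\,u,1)\ne0$ for all $u$ in the real unit sphere $S^5$. It contains $B_0$. On $D$ define
$$w(t,f)=t^2\int_{S^5}\frac{du}{f(\sqrt t\,u,1)} .$$
This does not depend on the choice of square root.

**Proposition 4.1.** *Multiply all the $\Omega_z$ by a suitable fixed unit complex number. Then, along every path in $D$ starting on $B_0$, the period $W$ is a smooth positive function times $w$.*

*Proof.* For $t\ne0$ the quadric $Q_t=\{q=ty^2\}$ is smooth. It contains the sphere $Y_t=\{[\sqrt t\,u:1]\}$, which is disjoint from $X$. Since $H_5(Q_t)=0$, the Gysin sequence shows that $Y_t$ is homologous to the tube over a unique primitive class $\beta\in H^4(X,\mathbb Q)\cong H_4(X,\mathbb Q)$.

In the chart $y=1$, the form $dx_0\cdots dx_5/dq$ restricts to $\frac12t^2du$ on $Y_t$. By Leray's formula, the residue volume form has period over $\beta$ equal to a nonzero constant times $w$. In particular $\beta\ne0$ for small $t$.

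The class $\beta$ is a flat section on $D\setminus B_0$ of a local system defined on $D$. It therefore extends across $B_0$. Take $f=y^5+f_0(x)$, and let $\zeta$ be a primitive fifth root of unity. The map $y\mapsto\zeta y$ sends $(X_{t,f},Y_t)$ to $(X_{\zeta^{-2}t,f},Y_{\zeta^{-2}t})$, preserving orientations. Letting $t\to0$, we see that $\beta$ is invariant under the deck group of $\pi$.

Hence $\beta$ is pulled back from $Q$. Being primitive, it is a nonzero multiple of $\alpha$. Both classes are flat, so the same relation holds on all of $B_0$ and along the given path. ∎

Near a point of $B_0$, the period $W$ therefore vanishes exactly on $B_0$.

### 4.2 A Real Path Through a Simple Zero

Put $x_0=i\tau$, and let $\sigma$ be complex conjugation in the coordinates $(\tau,x_1,\dots,x_5,y)$. Call $z$ *real* if $t$ and the coefficients of $f$ in these coordinates are real. The quadric becomes $x_1^2+\dots+x_5^2=\tau^2+ty^2$. For real $z\in D$ with $t\geq0$, the number $w$ is real, as the substitution $u_0\mapsto-u_0$ shows.

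**Proposition 4.2.** *There is a path of real points of $D$ with the following properties. It starts on $B_0$, and afterwards has $t>0$. The function $w$ is positive just after the start and later has a simple zero. The fixed set of $\sigma$ is always $S^4$.*

*Proof.* We first use binary quintics, which give singular 4-folds, and then perturb them. Let $f=y^5R(\tau/y)$, where
$$R(\tau)=(\tau+1)\prod_{j=1,2}(\tau-b_j)(\tau-\bar b_j).$$
Here $b_1,b_2$ lie in the upper half plane with the segment $i(0,1]$ removed, which is a connected set. For $0\le t\le1$, such an $f$ has no zero on $Y_t$. The real points of $X$ satisfy $\tau=-y\neq0$ and $x_1^2+\dots+x_5^2=(1+t)y^2$. They are smooth points of $X$ and form a 4-sphere.

First take $R=\tau^5+1$ and let $t$ run from $0$ to $1$. On $Y_t$ we have $\operatorname{Re}f=1$, so $w>0$ for $t>0$.

Next keep $t=1$ and move the roots to
$$b_1=\varepsilon+\tfrac i2,\qquad b_2=-\varepsilon+i(\tfrac12+\lambda\varepsilon),$$
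with $\varepsilon>0$ small and $\lambda\in[-5,-3]$. Up to a positive constant, $w$ is
$$I(\lambda)=2\operatorname{Re}\int_0^1\frac{(1-u^2)^{3/2}}{R(iu)}\,du .$$
Substitute $u=\frac12+\varepsilon v$. Then $(iu-b_1)(iu-b_2)=-\varepsilon^2(v+i)(v-\lambda-i)$. The other three factors of $R(iu)$ are bounded away from zero on $[0,1]$, and their product tends to $-(1+\frac i2)$ for fixed $v$. By dominated convergence and the residue theorem,
$$\varepsilon I(\lambda)\longrightarrow2\left(\tfrac34\right)^{3/2}\operatorname{Re}\frac{2\pi i}{(1+\frac i2)(\lambda+2i)}=\frac{8\pi}5\left(\tfrac34\right)^{3/2}\frac{\lambda+4}{\lambda^2+4}.$$
The convergence is $C^1$ in $\lambda$. Fix a small $\varepsilon$ and let $\lambda$ decrease from $-3$ to $-5$. Then $w$ crosses zero transversally.

Finally, add one small real quintic $g$ to every $f$ on this path. All the properties above persist, including smoothness at the real points. A singularity at a given nonreal point imposes 12 independent real linear conditions on $g$, because quintics separate first jets at two conjugate points. The point and the path parameter together vary in 11 real dimensions. By Sard's theorem, almost every small $g$ makes every member of the path smooth. ∎

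Along this path, $\sigma$ reverses the orientation of $Y_t$ and of the normal circles of $X$ in $Q_t$. It preserves the orientation of $X$. Hence $\sigma^*\alpha=\alpha$. Uniqueness in Yau's theorem gives $\sigma^*\omega=-\omega$.

Since $\Omega$ is a residue of real polynomials up to a fixed phase, $\sigma^*\Omega=\gamma\bar\Omega$ for a constant $\gamma$. This gives $W=\gamma\overline W$. As $W$ is real and not identically zero, $\gamma=1$. Thus
$$\sigma^*\Phi_{z,\theta}=\Phi_{z,-\theta}.\tag{4.1}$$

## 5 Spin(7) Instantons off the Hodge Locus

Fix $z_0\in B_0$, and let $A_0$ be the HYM connection of section 3.3.

### 5.1 Exclusion of Bubbling and Singularities

**Proposition 5.1.** *Let $z_i\to z_0$ and $(\theta_i,A_i,C_i)\in\overline{\mathcal M}(z_i)$. For large $i$ these points are smooth. After bundle isomorphisms, a subsequence of the $A_i$ converges to $A_0$ in $C^\infty$.*

*Proof.* Since $W(z_i)\to0$, equation (2.4) lets us assume that $\theta_i$ converges and that $m_i\to m$ weakly, with $m(X)=\frac54$. Let $Z$ be the set of $x$ such that $m(\overline{B}_R(x))\ge\frac12\varepsilon_0R^4$ for all $R\le R_0$. A covering argument gives $\mathcal H^4(Z)<\infty$.

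Near any other point, Proposition 2.3 applies for large $i$. So $Z$ is closed, and a subsequence of the $A_i$ converges smoothly up to gauge on $X\setminus Z$, to an instanton $A_\infty$. Its bundle has $w_2=H$, since any closed surface can be moved off the singular set of $A_i$.

By (2.4), $\|F_{A_i}^{0,2}\|_{L^2}\to0$, so $A_\infty$ is HYM. Proposition 2.3(1) supplies the growth condition in Proposition 3.1. The resulting sheaf satisfies
$$c_2(E)\cdot H^2=\tfrac52+\tfrac1{4\pi^2}\|F_{A_\infty}\|^2\le\tfrac52+2m(X)=5 .$$
By Theorem 3.2, $E\cong\pi^*S_\pm$ and equality holds. Hence $A_\infty$ is smooth on $X$, and $m=\frac1{8\pi^2}|F_{A_\infty}|^2\mathrm{vol}$.

This measure has 4-density zero everywhere, so $Z$ is empty. Therefore $C_i=0$ for large $i$, and the $A_i$ extend smoothly and converge on all of $X$. The limit has class $\frac14H^2+\alpha$, which excludes $S_-$. ∎

### 5.2 Existence and Uniqueness

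*Proof of Theorem 1.1.* For $z$ near $z_0$, identify $\Lambda^2_7(z,\theta)$ with $\Lambda_7^2(z_0,\theta)$ by orthogonal projection. In high Sobolev spaces, consider the equations
$$d_{A_0}^*a=0,\qquad\pi_7^{z,\theta}F_{A_0+a}=\ell\,\psi_\theta\tag{5.1}$$
for a 1-form $a$ and a real number $\ell$. By Proposition 3.3, the linearisation in $(a,\ell)$ at $z_0$ is invertible for every $\theta$. The implicit function theorem gives a unique small solution $a(z,\theta),\ell(z,\theta)$. It is smooth in $(z,\theta)$ for $z$ in a ball $U$ and all $\theta\in\mathbb R$.

*Existence.* Uniqueness and $\psi_{\theta+2\pi}=-\psi_\theta$ give
$$\ell(z,\theta+2\pi)=-\ell(z,\theta).$$
So $\ell(z,\cdot)$ has a zero for every $z\in U$. At a zero, $A_0+a$ is an instanton, and it is smooth by elliptic regularity.

*Uniqueness.* By Proposition 5.1, we may shrink $U$ so that every ideal instanton over $U$ is smooth and close to $A_0$. In Coulomb gauge it then solves (5.1) with $\ell=0$. By Proposition 4.1, we may also assume that $W\ne0$ on $U\setminus B_0$. There (2.4) determines $\theta$ modulo $2\pi$, so $\overline{\mathcal M}(z)$ is one point.

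Since $W\neq0$, the class $\kappa(P)$ is not of type $(2,2)$. Thus $P$ has no holomorphic structure, and the instanton is not HYM. Its holonomy is SO(3) by Proposition 2.2.

*Regularity.* Fix $z\in U\setminus B_0$, and integrate (2.3) for the connection $A_0+a(z,\theta)$. By (5.1), its component $\varphi_+$ is $\ell$ times a form depending smoothly on $\theta$. Hence
$$\operatorname{Im}(e^{i\theta}W)=\ell(z,\theta)\,h(\theta)$$
for a smooth function $h$. Differentiating at the zero of $\ell$ gives $|W|=h\,\partial_\theta\ell$. So $\partial_\theta\ell\ne0$. We may therefore exchange the unknown $\ell$ for $\theta$ in the invertible linearisation of (5.1). This is the invertibility required in (1.1). ∎

### 5.3 The Moduli Space

*Proof of Theorem 1.2.* Use the path of Proposition 4.2. Let $z(0)$ be a point on it with small $t>0$, so that Theorem 1.1 applies.

At the simple zero $z_*$, we have $W=0$ and $dW\ne0$. First derivatives of $[\Omega_z]$ lie in $H^{4,0}\oplus H^{3,1}$, by Griffiths transversality (Voisin [23]). Hence $\alpha^{3,1}\ne0$ at $z_*$. Inequality (2.5) then fails on a neighbourhood of $z_*$, so $\overline{\mathcal M}(z)$ is empty there. Take $z(1)=z_*$. Reducible instantons are excluded by Proposition 2.2. ∎

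*Proof of Theorem 1.3.* By (4.1), the form $\Phi_{z(s),0}$ descends to $X/\sigma$. Since $\sigma^*H=-H$, this orbifold has $b_1=b_2=0$. At $s=0$ we have $W>0$, so the unique instanton $A$ has phase zero.

The connection $\sigma^*A$ is also an instanton of phase zero, with the same $w_2$ and $\kappa$. It is therefore isomorphic to $A$. The isomorphism is unique, since $A$ has trivial stabiliser. It thus defines an involution of $P$ covering $\sigma$, which we transport along the path.

By (4.1), the invertible linearisation of (1.1) is equivariant, with $\sigma$ acting by $-1$ on the variable $\theta$. Taking invariant parts removes that variable. So $(d_A^*,\pi_7d_A)$ is invertible on invariant sections. This proves that the index is zero and that $A$ is rigid and unobstructed on $X/\sigma$. The assertions about ideal instantons at the two ends follow from Theorems 1.1 and 1.2. ∎

We finish by describing how the instanton is lost.

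**Corollary 5.2.** *The smooth instantons on $P$ along the path of Theorem 1.2 have unbounded curvature. The same holds for every nearby path in $B$. Along a generic nearby path, no ideal instanton $(A,C)$ has $A$ HYM. In particular, no bubbling limit along such a path is HYM.*

*Proof.* If the curvature were bounded, the space of triples $(s,\theta,[A])$ would be compact by Uhlenbeck's theorem. By Proposition 2.2, it lies in the locus of trivial stabiliser, where it is the zero set of a Fredholm section of index one. This section has one transverse zero at $s=0$ and none at $s=1$. A small perturbation would give a compact 1-manifold with a single boundary point, which is impossible.

By the Noether-Lefschetz theorem (Deligne [4]), the rational $(2,2)$-classes of $X_z$ are multiples of $H^2$ outside a countable union of proper analytic subsets of $B$. A generic path avoids these subsets.

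Suppose that $(A,C)$ is an ideal instanton on such a path with $A$ HYM. The form $\omega$ is self-dual on Cayley planes, so $\langle C,\omega^2\rangle\ge0$. Proposition 3.1 then gives a stable sheaf with $c_2(E)\cdot H^2\le5$. On the other hand, $c_2(E)=kH^2$ with $k$ rational and $10k^2\in\mathbb Z$, so $k\in\mathbb Z$. Bogomolov's inequality gives $k\ge1$. Thus $c_2(E)\cdot H^2\ge10$, a contradiction. ∎

Over $B_0$, the moduli space is the circle of phases of one HYM connection, with a Möbius obstruction bundle. Just off $B_0$ it is one non-HYM instanton, and near $z_*$ it is empty. The compact analogue of the suggestion in [17] fails along generic paths, since the missing limits are not HYM.

We have not identified these limits. The 4-folds in section 4.2 are close to unions of five quadrics, whose affine parts are copies of $T^*S^4$. This suggests that the instanton is lost by bubbling along special Lagrangian spheres, with the instantons of [17] as local models.
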